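\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\St}{\mathrm{St}}

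\begin{document}

\title{Higher extensions of irreducible representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any reductive $p$-adic group, we determine all Ext groups between two irreducible representations if one of them is tempered, or if their cuspidal support is that of a discrete series. In the second case the Ext algebra is Koszul; in general it is not. We also show that any two irreducible unitary representations of $\GL_N$ with the same cuspidal support have a nonzero Ext group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $k$ of any characteristic. Two irreducible smooth representations of $G$ can have a nonzero Ext group only if both occur in one representation $i_P^G\sigma$ induced from a supercuspidal $\sigma$. Adler and Prasad \cite[Theorem 1]{AP} found these groups when $P$ is maximal. For other $P$ they are known for generalized Steinberg representations \cite{Da,Or}, whose Ext algebra is Koszul \cite{CS}, and for two tempered representations, by Opdam and Solleveld \cite{OS}. There are also partial results on $\Ext^1$ \cite{Ch2}, and recent calculations for Speh modules and their relatives \cite{CZ,Che}. It is suggested in \cite{OS} that some form of Kazhdan--Lusztig polynomials is needed outside the tempered range. We prove formulas of this kind, with no restriction on $G$ or $P$.

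We write $\Ext^i$ for Ext in the category $\RR(G)$ of smooth complex representations, and $\Ext^i_\chi$ for Ext in the subcategory with central character $\chi$. The two differ by an exterior algebra on $z$ generators, where $z$ is the split rank of the center of $G$.

Fix a cuspidal support $\theta$, and let $\Pi$ be the finite set of irreducible representations with that support. Each $x\in\Pi$ is the Langlands quotient of a standard representation $I_x=i_P^G(\tau_\nu)$. Here $\nu$ is a real unramified twist, and the tempered representation $\tau$ is a summand of a representation induced from a discrete series $\delta$. It corresponds to an irreducible projective representation $\rho_x$ of the $R$-group $R$ of $\delta$. Write $x\sim y$ if $x$ and $y$ have the same $(P,\nu,\delta)$ up to conjugacy. The group $R$ acts on the space $E=\bigoplus_d E_d$ of basic invariants of the reflection group attached to $\delta$ (see \S\ref{sec:prelim}). Put
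$$
D_{x,y}(v)=\sum_{i,d}(-1)^iv^{2d}\dim\Hom_R\bigl((\Lambda^iE)_d\otimes\rho_x,\rho_y\bigr)
$$
if $x\sim y$, and $D_{x,y}=0$ otherwise.

We will grade the irreducible and standard representations. Let $m_{x,\pi}(v)$ be the graded multiplicity of $\pi$ in $I_x$, and define polynomials $q_{x,\pi}$ by inversion:
$$
[I_x]=\sum_\pi m_{x,\pi}(v)[\pi],\qquad [\pi]=\sum_x q_{x,\pi}(v)[I_x].
$$
The integers $q_{x,\pi}(1)$ are thus the usual coefficients expressing the character of $\pi$ in standard characters.

\begin{thm}\label{thm:discrete}
Suppose that $\Pi$ contains an essentially square-integrable representation. Let $\chi$ be its central character, and let $\pi,\pi'$ range over $\Pi$.
\begin{enumerate}[(a)]
\item The algebra $\bigoplus_{\pi,\pi'}\Ext^*_\chi(\pi,\pi')$ is Koszul. In particular, it is generated in degrees $0$ and $1$.
\item There are signs $\sgn(\pi)$ such that $\Ext^i_\chi(\pi,\pi')=0$ unless $(-1)^i=\sgn(\pi)\sgn(\pi')$. Hence $\sum_i\dim\Ext^i_\chi(\pi,\pi')$ is the absolute value of the Euler--Poincar\'e pairing of $\pi$ and $\pi'$.
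\item The coefficient of $v^j$ in $m_{x,\pi}$ is the multiplicity of $\pi$ in $\rad^jI_x/\rad^{j+1}I_x$, and
$$
\sum_i\dim\Ext^i_\chi(\pi,\pi')\,t^i
=\frac1{(1-t^2)^z}\sum_{x,y\in\Pi}q_{x,\pi}(-t)\,D_{x,y}(t)\,q_{y,\pi'}(-t).
$$
\end{enumerate}
\end{thm}

\begin{rem}
If $P$ is maximal and $\Pi=\{\pi,\delta\}$, then $[\pi]=[I_\pi]-v[\delta]$. The formula gives $1$ for equal representations and $t$ for distinct ones, as in \cite{AP}. The other cases of the theorem of Adler and Prasad concern irreducible standard representations, and are contained in Proposition \ref{prop:standard}.
\end{rem}

In the next theorem no discrete series is required. Put $p_{\pi,\pi'}(t)=\sum_i\dim\Ext^i(\pi,\pi')\,t^i$. For tempered $\tau\sim\tau'$, the theorem of Opdam and Solleveld says that $p_{\tau,\tau'}(t)=\sum_i\dim\Hom_R(\Lambda^iE\otimes\rho_\tau,\rho_{\tau'})\,t^i$.

\begin{thm}\label{thm:tempered}
Let $\tau\in\Pi$ be tempered and let $\pi\in\Pi$ be arbitrary. Then $q_{\tau,\pi}(-t)$ has nonnegative coefficients, whose sum is $|q_{\tau,\pi}(1)|$, and
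$$
p_{\tau,\pi}(t)=p_{\pi,\tau}(t)=\sum_{\tau'\sim\tau}p_{\tau,\tau'}(t)\,q_{\tau',\pi}(-t).
$$
\end{thm}

For example, if $G=\GL_N(k)$ and $\tau$ is induced from $r$ discrete series, then $p_{\tau,\pi}(t)=(1+t)^rq_{\tau,\pi}(-t)$. For this group we also prove the following.

\begin{thm}\label{thm:unitary}
Two irreducible unitary representations $\pi,\pi'$ of $\GL_N(k)$ satisfy $\Ext^i(\pi,\pi')\ne0$ for some $i$ if and only if they have the same cuspidal support.
\end{thm}

\begin{rem}
For representations of Arthur type this is a conjecture of Chan and Prasad, which Chan and Zhou \cite{CZ} proved when one of the two is a Speh module. They also report having been shown an AI-generated proof of that conjecture by Q.~Chen; we have not seen it. Theorem \ref{thm:unitary} includes the complementary series as well.
\end{rem}

One would like Theorem \ref{thm:discrete}(a) to hold for every cuspidal support. We show in \S\ref{sec:question} that it fails for $\GL_4(k)$. For arbitrary $\pi,\pi'$ we obtain the graded Euler characteristic and bounds on the degrees that occur (Corollary \ref{cor:euler} and Proposition \ref{prop:bounds}), but we do not determine the individual Ext groups in that generality.

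These bounds are the main point of the paper. The grading makes $\Ext^i(\pi,\pi')$ live in degrees at least $i$. Homological duality then confines it to degrees at most $i+e$, where $e$ is read off from Harish-Chandra's $\mu$-function. In the situations of Theorems \ref{thm:discrete} and \ref{thm:tempered}, a known exterior algebra uses up this whole interval, so nothing else can cancel in the Euler characteristic.

\begin{rem}
Several tools are adapted from earlier work. The grading is that of quiver Hecke algebras \cite{BK,De}. Its positivity is proved by the convolution method of \cite{CG,VV,Sa}, with unequal parameters handled by the geometry of Kato \cite{Ka1} and Antor \cite{An}. Orthogonality of graded standard modules in a geometric setting is in \cite{Ka2}. The ungraded duality is in \cite{SS,NP,Ch1}. Deducing Koszulity from positivity and duality is a device used for other algebras in \cite{BM}.
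\end{rem}

\section{Preliminary results for Theorems \ref{thm:discrete} and \ref{thm:tempered}}\label{sec:prelim}

For a Levi subgroup $L$ put $\fa_L^*=X^*(L)\otimes\R$, and write $\omega_\xi$ for the unramified twist of a representation $\omega$ by $\xi\in\fa_L^*\otimes\C$. Write $\theta=(M,\sigma_\lambda)$ with $\sigma$ unitary and $\lambda\in\fa_M^*$. Put $\ft=\fa_M^*\otimes\C$ and $n=\dim\ft$. Let $\CC$ be the category of finite-length representations with constituents in $\Pi$.

We use the following consequence of the Artin--Rees lemma without comment. For an algebra finite over a noetherian central subalgebra, Ext between finite-length modules supported at one maximal ideal can be computed, as Yoneda Ext, in the category of such modules. By Bernstein's theory, the groups we want therefore depend only on $\CC$.

\begin{prop}\label{prop:solleveld}
Let $W'$ be the stabilizer of $\sigma$ in $N_G(M)/M$. There is a reduced root system $\Phi$ of real linear forms on $\ft$, vanishing on $\fa_G^*$, such that $W'=W\rtimes\Gamma$, where $W=W(\Phi)$ and $\Gamma$ preserves the positive roots. There are also $W'$-invariant numbers $c_\alpha>0$ and a unitary $2$-cocycle $\natural$ of $\Gamma$ with the following properties. Let $\HH=\C[\ft]\otimes\C[W',\natural]$ be the algebra with cross relations
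$$
T_\gamma f=\gamma(f)T_\gamma,\qquad T_{s_\alpha}f-s_\alpha(f)T_{s_\alpha}=c_\alpha\frac{f-s_\alpha f}{\alpha}
\qquad(\gamma\in\Gamma,\ \alpha\text{ simple}).
$$
\begin{enumerate}[(a)]
\item $\CC$ is equivalent to the category of finite-dimensional $\HH$-modules with weights in $W'\lambda$. The equivalence is linear over the completed Bernstein center, identified with the completion of $\C[\ft]^{W'}$ at $\lambda$ by $\xi\mapsto\sigma_\xi$.
\item Near $\xi=\lambda$, the function $\mu^G(\sigma_\xi)$ is a unit times $\prod_{\alpha\in\Phi}\alpha(\xi)/(\alpha(\xi)-c_\alpha)$. The same holds for $\mu^L$, $L\supset M$, with the roots that vanish on $\fa_L^*$.
\end{enumerate}
\end{prop}

\begin{proof}
See Solleveld \cite[Theorem B]{So}. There $\Phi$ and $c$ are defined by the zeros and poles of $\mu$, and the equivalence is constructed by localizing over the center.
\end{proof}

Put
$$
\Phi_0=\{\alpha\mid\alpha(\lambda)=0\},\qquad
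\Phi_1=\{\alpha\mid\alpha(\lambda)=c_\alpha\},\qquad
e=n+|\Phi_0|-|\Phi_1|.
$$

Let $\delta$ be a discrete series of a Levi subgroup $L$, and let $\fa=\fa_L^*\otimes\C$. The stabilizer of $\delta$ in $N_G(L)/L$ acts faithfully on $\fa$. It equals $W_\delta\rtimes R$, where the reflections in the reflection group $W_\delta$ correspond to the rank-one factors of $\mu^G$ that vanish at $\delta$. Write $\C[\fa]^{W_\delta}=\mathrm{Sym}(E)$, with $E=\bigoplus E_d$ an $R$-stable graded space of generators defined over $\R$. Let $\widehat{\mathrm{Sym}}(E)$ be its completion. In the definition of $D_{x,y}$, these objects are formed with the Levi factor of $P$ in place of $G$.

\begin{prop}\label{prop:OS}
The category $\TT_\delta$ of finite-length representations whose constituents occur in the representation induced from $\delta$ is equivalent to the category of finite-dimensional modules over
$$
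C=\widehat{\mathrm{Sym}}(E)\rtimes\C[R,\kappa],
$$
for some $2$-cocycle $\kappa$. The center of $C$ acts on the family induced from $\delta_\xi$ as functions of $\xi\in\fa$. The inclusion of $\TT_\delta$ in $\RR(G)$ preserves Ext groups, and so
$$
\Ext^i(\tau,\tau')=\Hom_R(\Lambda^iE\otimes\rho_\tau,\rho_{\tau'})
$$
for irreducible $\tau,\tau'\in\TT_\delta$. All Ext groups between the categories of non-conjugate pairs $(L,\delta)$ vanish.
\end{prop}

\begin{proof}
These are Theorems 1--3 in the introduction of \cite{OS}, together with the comparison of Ext groups by which they are proved there.
\end{proof}

\begin{prop}\label{prop:e}
If the representation induced from $\delta$ has cuspidal support $\theta$, up to a twist by $\fa_G^*$, then $e=\sum_d(2d-1)\dim E_d$. In particular, $e=z$ if $L=G$.
\end{prop}

\begin{proof}
We may assume that $M\subset L$ and that $\delta$ has support $(M,\sigma_\lambda)$. Let $r=\dim\fa$. By Heiermann \cite[Corollaire 8.7]{He}, $\mu^L$ has a pole of order $n-r$ at $\sigma_\lambda$, zeros being counted negatively. Now $\mu^G(\delta_\xi)$ is a constant multiple of $(\mu^G/\mu^L)(\sigma_{\lambda+\xi})$. So it vanishes at $\xi=0$ to order $(e-n)+(n-r)=e-r$. It is also a product of rank-one factors, each vanishing at $\delta$ to order $0$ or $2$. (For these facts see \cite[\S\S IV.1, IV.3, V.2]{Wa}.) Thus $e-r$ is twice the number of reflections in $W_\delta$, and that number is $\sum_d(d-1)\dim E_d$.
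\end{proof}

Fix a Weyl-invariant inner product. For $x\in\Pi$ with Langlands data $(P,\tau,\nu)$, write $\nu_x=\nu$ and $J_x=i_{\bar P}^G(\tau_\nu)$, where $\bar P$ is the opposite parabolic.

\begin{prop}\label{prop:langlands}
The representation $x$ is the head of $I_x$ and the socle of $J_x$, and occurs once in each. Their other constituents $\pi$ have $|\nu_\pi|<|\nu|$. If $\pi$ has Langlands data $(P',\tau',\nu')$ with $|\nu'|\le|\nu|$, then the part of the Jacquet module $r_{\bar P}\pi$ with real central exponent $\nu$ is $\tau'_\nu$ if $(P',\nu')=(P,\nu)$, and is zero otherwise.
\end{prop}

\begin{proof}
This belongs to the Langlands classification; see \cite[\S VII.4]{Re}. For the last assertion, suppose that the term of $r_{\bar P}I_\pi$ indexed by $w$ in the geometric lemma has exponent $\nu$. Since $\tau'$ is tempered, $|\nu|^2\le(w\nu',\nu)$. Hence $w\nu'=\nu$, so $\nu'=\nu$ and $w$ lies in the trivial double coset.
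\end{proof}

\section{A construction of the grading}

Let $\widehat\HH$ be the completion of $\HH$ at the central character $W'\lambda$. It contains $\widehat S=\bigoplus_{\eta\in W'\lambda}\C[[\ft]]1_\eta$, where on the summand $1_\eta$ we use coordinates centered at $\eta$. Put $S=\bigoplus_\eta\C[\ft]1_\eta$. By \cite[\S5]{Lu}, $\widehat\HH$ embeds in the twisted crossed product of $W'$ with the ring of fractions of $\widehat S$. If $u_w$ denotes the standard basis of the crossed product, then $T_\gamma=u_\gamma$ and
$$
T_{s_\alpha}-1=b_\alpha(u_{s_\alpha}-1),\qquad
b_\alpha1_\eta=\frac{\alpha+\alpha(\eta)-c_\alpha}{\alpha+\alpha(\eta)}1_\eta.
$$

Let $h(\eta)=\#\{\beta>0\mid\beta(\eta)=c_\beta\}$. If $f$ is a homogeneous rational function of degree $d$, give $fu_w1_\eta$ the degree $2d+h(\eta)-h(w\eta)$. Call a sum of such terms of one degree homogeneous. Let $K$ be the graded algebra spanned by the homogeneous elements of $\widehat\HH$. For $\alpha$ simple, put
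$$
\psi_\alpha1_\eta=
\begin{cases}
\alpha^{-1}(1-u_{s_\alpha})1_\eta&\text{if }\alpha(\eta)=0,\\
\alpha u_{s_\alpha}1_\eta&\text{if }\alpha(\eta)=-c_\alpha,\\
u_{s_\alpha}1_\eta&\text{otherwise.}
\end{cases}
$$
Let $\psi_w$ be the product of these along a chosen reduced word for $w\in W$. Then
\begin{equation}\label{eq:deg}
\begin{split}
\deg\psi_w1_\eta={}&\#\{\beta>0\mid w\beta<0,\ \beta(\eta)=\pm c_\beta\}\\
&-2\#\{\beta>0\mid w\beta<0,\ \beta(\eta)=0\}.
\end{split}
\end{equation}

The formula for $T_{s_\alpha}$ shows that $\psi_\alpha\in\widehat S^\times T_{s_\alpha}+\widehat S$. So the $\psi_wu_\gamma$ form a basis of $\widehat\HH$ over $\widehat S$ on either side. By triangularity, the coefficients of a homogeneous element in this basis are homogeneous, hence polynomial. Thus the $\psi_wu_\gamma$ form a basis of $K$ over $S$. It follows that $K$ is finite over the central subalgebra $Z=S^{W'}$, and has completion $\widehat\HH$. We identify $\CC$ with the category of finite-dimensional $K$-modules on which $Z_{>0}$ is nilpotent.

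The simple objects of $\CC$ are modules over the finite-dimensional graded algebra $K/Z_{>0}K$, so they admit gradings, unique up to shift. We write $N\sh j$ for $N$ with its degrees raised by $j$, and put $[N\sh j]=v^j[N]$. Call $N$ \emph{balanced} if $\dim N_j=\dim N_{-j}$ for all $j$.

\begin{prop}\label{prop:positive}
Every $\pi\in\Pi$ has a balanced grading. With these gradings, every composition factor of the radical of the graded projective cover $P_\pi$ is of the form $\pi'\sh j$ with $j>0$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma=1$ and that $\Phi$ is irreducible and spans $\ft^*$. Let $\mathsf G$ be the simply connected group with root system $\Phi$ over $\overline{\mathbb F}_p$. If there are two root lengths, take $p\in\{2,3\}$ to be the ratio of their squares. For each root length there is then a $\mathsf G$-module whose nonzero weights are the roots of that length, each occurring once. Indeed, for two lengths one takes the kernel and the image of the differential of the special isogeny (cf.\ \cite{An}), and for one length the adjoint module.

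Let $V$ be the sum of the weight spaces of these modules for the weights in $\Phi_1$. Since $c_\alpha\neq0$, it is stable under the Levi subgroup $\mathsf G_0$ with roots $\Phi_0$. For $\eta=w\lambda$, the roots in $w^{-1}\Phi^+$ determine a Borel subgroup $\mathsf B_\eta\subset\mathsf G_0$ and a $\mathsf B_\eta$-stable subspace $V_\eta\subset V$ of dimension $h(\eta)$. The smooth variety $X_\eta=\mathsf G_0\times^{\mathsf B_\eta}V_\eta$ is projective over $V$. Let $\LL$ be the sum over $\eta$ of the direct images of $\overline{\mathbb Q}_\ell[\dim X_\eta]$, where $\ell\ne p$, and identify $\overline{\mathbb Q}_\ell$ with $\C$.

We claim that $K'=\Ext^*_{\mathsf G_0}(\LL,\LL)$ is isomorphic to $K$ as a graded algebra. As in \cite[\S8.6]{CG}, $K'$ is the equivariant Borel--Moore homology of the varieties $X_\eta\times_VX_{\eta'}$. Such a variety is partitioned into vector bundles $Y_w$ over the $\mathsf G_0$-orbits of pairs of flags, indexed by the $w\in W$ with $w\eta=\eta'$. Each $Y_w$ contributes a free $\C[\ft]$-module on one generator, of degree $\dim X_\eta+\dim X_{\eta'}-2\dim Y_w$. Counting roots, this degree is \eqref{eq:deg}. So $K'$ and $K$ have the same graded dimension.

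Both algebras act on $S=\bigoplus H^*_{\mathsf G_0}(X_\eta)$, compatibly with degrees, and $K$ acts faithfully. The diagonal classes in $K'$ give multiplication by $S$. If $\alpha(\eta)=0$, then $V_\eta$ is stable under a minimal parabolic subgroup, and push-pull along the resulting $\mathbb P^1$-bundle gives $\pm\psi_\alpha1_\eta$. Otherwise one of $X_\eta$, $X_{s_\alpha\eta}$ is a subbundle of corank at most one in the other, and push-forward or restriction gives $\pm\psi_\alpha1_\eta$. Hence the image of $K'$ contains $K$, and the claim follows by comparing dimensions.

By the decomposition and relative hard Lefschetz theorems \cite{BBD}, $\LL=\bigoplus_aN_a\otimes\mathrm{IC}_a$, with distinct simple perverse sheaves $\mathrm{IC}_a$ and balanced graded spaces $N_a$. The algebra $\bigoplus\Ext^*_{\mathsf G_0}(\mathrm{IC}_a,\mathrm{IC}_b)$ vanishes in negative degrees, and is spanned in degree $0$ by the identity maps. So the $N_a$ are the simple modules, and the proposition holds in this case.

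The assertion passes to products and tensor products of graded algebras, and it holds for polynomial rings. It therefore holds in general for the subalgebra $K^\circ=\bigoplus_{w\in W}S\psi_w$. Finally $K=K^\circ\rtimes\C[\Gamma,\natural]$, and $\Gamma$ permutes the balanced simple $K^\circ$-modules. Inducing one of these to $K$ gives a sum of balanced simple modules, and up to shift every simple module occurs in this way. Inducing its projective cover gives the projective cover of that sum, and the radical is the induced radical.
\end{proof}

From now on each $\pi\in\Pi$ has its balanced grading. The algebra $A=\End(\bigoplus P_\pi)^{\mathrm{op}}$ is graded Morita equivalent to $K$. It has $A_{<0}=0$ and $A_0=\C^\Pi$. For finite-dimensional graded modules we have $\Ext^i(N,N')=\bigoplus_j\Ext^i(N,N')_j$, where the part of \emph{degree} $j$ is Ext from $N$ to $N'\sh j$ in the graded category. Put
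$$
\EP_v(N,N')=\sum_{i,j}(-1)^iv^j\dim\Ext^i(N,N')_j.
$$

Splitting off $\fa_G^*$ from $\ft$ writes $K$ as the tensor product of a graded algebra $K_\chi$ and a polynomial ring in $z$ variables of degree $2$. The $K_\chi$-modules in $\CC$ are those with a central character. Hence
\begin{equation}\label{eq:center}
\Ext^*(\pi,\pi')=\Ext^*_\chi(\pi,\pi')\otimes\Lambda^*\C^z,
\end{equation}
compatibly with products, where $\C^z$ lies in $\Ext^1$ and has degree $2$.

\begin{prop}\label{prop:dual}
There is a conjugate-linear graded anti-involution $\dagger$ of $K$ such that every $\pi\in\Pi$ is isomorphic to its Hermitian dual $\pi^\dagger$. Consequently $\dim\Ext^i(\pi,\pi')_j=\dim\Ext^i(\pi',\pi)_j$.
\end{prop}

\begin{proof}
Let $\bullet$ be the conjugate-linear anti-involution of $\HH$ that fixes real polynomials and inverts each $T_w$ (cf.\ \cite{BC}). It extends to $\widehat\HH$ since $\lambda$ is real. We have $u_w^\bullet=bu_w^{-1}b^{-1}$, where $b=\prod_{\beta>0}b_\beta$. Write $b=b_0b_1$, where $b_1\in\widehat S^\times$ and $b_01_\eta$ is real and homogeneous of polynomial degree $h(\eta)-|\Phi_0|/2$. Then $a^\dagger=b_1^{-1}a^\bullet b_1$ preserves $\widehat\HH$, and $(fu_w)^\dagger=b_0u_w^{-1}\bar fb_0^{-1}$. This shows that $\dagger$ is an involution and preserves degrees.

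The dual of a balanced module is balanced, and $\dagger$ differs from $\bullet$ by an inner automorphism. So it is enough to show that $\tr(a^\bullet\mid\pi)=\overline{\tr(a\mid\pi)}$ for $a\in\HH$. We use a spanning set for the cocenter, as in \cite{CH}. Filter $\HH$ by polynomial degree. In the associated graded algebra, $[y,fT_w]=(y-wy)fT_w$ for $y\in\ft^*$. Hence $\HH/[\HH,\HH]$ is spanned by the $fT_w$, where $w$ runs over representatives of the conjugacy classes of $W'$, and $f$ is a real element of $\mathrm{Sym}((\ft^*)^w)$.

Choose each representative so that a generic real vector of $(\ft^*)^w$ is dominant. Then $w$ is a product of simple reflections and an element of $\Gamma$, all fixing $(\ft^*)^w$ pointwise. So $T_w$ commutes with $f$. On $\pi$, the eigenvalues of $f$ are real and those of $T_w$ have absolute value one. The traces of $fT_w$ and $T_w^{-1}f$ are therefore conjugate.
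\end{proof}

\begin{prop}\label{prop:bounds}
There are signs $\sgn(\pi)$ such that $\Ext^i(\pi,\pi')_j\ne0$ implies
$$
i\le j\le i+e\qquad\text{and}\qquad(-1)^j=\sgn(\pi)\sgn(\pi').
$$
Moreover, there is a permutation $\pi\mapsto\pi^\sharp$ of $\Pi$ with
\begin{equation}\label{eq:serre}
\dim\Ext^i(\pi,\pi')_j=\dim\Ext^{n-i}(\pi^\sharp,\pi')_{n+e-j}.
\end{equation}
\end{prop}

\begin{proof}
The degrees in $1_{\eta'}K1_\eta$ have the parity of $h(\eta)-h(\eta')$. So the category of graded modules is the sum of two subcategories, according to the value of $(-1)^{j+h(\eta)}$ on $1_\eta N_j$. Let $\sgn(\pi)$ be this value for $N=\pi$. The parity condition follows.

The dimension of $\Ext^i(\pi,\pi')_j$ is the multiplicity of $P_{\pi'}\sh j$ in the $i$-th term of the minimal projective resolution of $\pi$. Hence $j\ge i$ by Proposition \ref{prop:positive}. The resolution is finite, because $\RR(G)$ has finite cohomological dimension. The upper bound follows from the lower bound and \eqref{eq:serre}, which we now prove.

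Let $w_0\in W$ be the longest element, and let $\phi\colon K\to S$ take the left coefficient of $\psi_{w_0}$. By \eqref{eq:deg}, $\phi$ has degree $|\Phi_0|-|\Phi_1|=e-n$. Looking at the coefficient of $u_{w_0}$, we see that $\phi(af)=\phi(a)w_0(f)$ for $f\in S$. We also see that $\phi(\psi_w\psi_{y^{-1}w_0})$ is $1$ if $w=y$, and is $0$ if $w\ne y$ and $w$ is not longer than $y$. Therefore $a'\mapsto\phi(\,\cdot\,a')$ is an isomorphism of left $K$-modules
$$
K\sh{e-n}\cong\Hom_S(K,S).
$$
For a finite-dimensional graded module $N$ it follows that $\Ext^i_K(N,K)=\Ext^i_S(N,S)\sh{n-e}$, with the usual gradings on these modules. This vanishes for $i\ne n$. For $i=n$ it is $N^*\sh{-n-e}$ as a graded vector space.

Use $\dagger$ to regard right modules as left modules. Then $\Ext^n_K(-,K)$ is an exact duality on finite-dimensional graded modules. It takes $\pi$ to a simple module, which by its graded dimension is $\pi^\sharp\sh{-n-e}$ for some $\pi^\sharp\in\Pi$. The functor $\Hom_K(-,K)$ turns the minimal resolution of $\pi$ into that of $\pi^\sharp\sh{-n-e}$, read backwards. By Proposition \ref{prop:dual}, it takes $P_{\pi'}\sh j$ to $P_{\pi'}\sh{-j}$. This proves \eqref{eq:serre}.
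\end{proof}

The representation $\pi^\sharp$ is the Aubert--Zelevinsky dual of $\pi$, since by \cite{NP} the latter is characterized by $\Ext^n(\pi,\pi^\sharp)\ne0$.

\section{Preliminaries on standard representations}

\begin{prop}\label{prop:standard}
The representations $I_x$ and $J_x$ have gradings in which their head and socle, respectively, are $x$, and $I_x^\dagger\cong J_x$. The groups $\Ext^i(I_x,J_y)$ vanish unless $x\sim y$. If $x\sim y$, then
$$
\Ext^i(I_x,J_y)\cong\Hom_R(\Lambda^iE\otimes\rho_x,\rho_y),
$$
and $(\Lambda^iE)_d$ gives the part of degree $2d$. Thus $\EP_v(I_x,J_y)=D_{x,y}(v)$.
\end{prop}

\begin{proof}
Let $(P,\nu,\delta)$ be attached to $x$, and let $L$ be the Levi factor of $P$. Let $\TT$ be the category $\TT_\delta$ for $L$, twisted by $\nu$. Let $\CC'\subset\CC$ consist of the objects whose constituents $\pi$ have $|\nu_\pi|\le|\nu|$. For $N\in\CC'$, Propositions \ref{prop:OS} and \ref{prop:langlands} split $r_{\bar P}N$ into an object $F(N)$ of $\TT$ and an object with no Ext to or from $\TT$. The functor $F$ is exact, and kills exactly the irreducibles $\pi\not\sim x$. By the two forms of Frobenius reciprocity, for $X\in\TT$,
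\begin{equation}\label{eq:frob}
\Ext^i(i_P^GX,N)=\Ext^i_L(X,FN),\qquad
\Ext^i(N,i_{\bar P}^GX)=\Ext^i_L(FN,X).
\end{equation}
Also $Fi_P^G$ and $Fi_{\bar P}^G$ are the identity. Applying \eqref{eq:frob} for whichever of $x,y$ has the larger $|\nu|$ gives the asserted Ext groups, apart from their grading.

It also follows that $F$ identifies $\TT$ with a Serre quotient of $\CC'$. Let $A'$ be the quotient of $A$ by the idempotents of the irreducibles outside $\CC'$. Let $\epsilon$ be the sum of the idempotents of the $y\sim x$, and put $B=\epsilon A'\epsilon$. Then $\TT$ is the category of finite-dimensional nilpotent $B$-modules, and $F$ is multiplication by $\epsilon$. Its adjoints $i_P^G$ and $i_{\bar P}^G$ are $A'\epsilon\otimes_B-$ and $\Hom_B(\epsilon A',-)$. This grades $I_x$ and $J_x$. The duality $\dagger$ preserves $\CC'$ and the kernel of $F$, so it exchanges the two adjoints, and $I_x^\dagger\cong J_x$. The isomorphism $\Ext^i_B(Fx,Fy)\to\Ext^i(I_x,J_y)$ is obtained by applying $i_P^G$ and composing with $I_y\to J_y$, so it preserves degrees.

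It remains to identify the grading on Ext over $B$. The completion of $B$ is Morita equivalent to the algebra $C$ of Proposition \ref{prop:OS}. Taking the projective cover of $Fy$ with multiplicity $\dim\rho_y$, we realize $C$ as the completion of a nonnegatively graded algebra. Its part of degree $0$ is a complement to the radical, and by the Wedderburn--Malcev theorem we may assume it is $\C[R,\kappa]$. Let $\partial$ be the derivation of $C$ given by this grading. Let $\partial_0$ be the one given by placing $E_d$ in degree $2d$.

The Bernstein center maps to the center of $C$ by restriction of functions from $\ft$ to the linear subspace $\fa$. So $\partial$ and $\partial_0$ agree on the image of the completion of $Z$. The center of $C$ is a domain integral over this image, so they agree on the whole center. Since $R$ acts faithfully on $E$, the algebra $C$ becomes central simple over the fraction field of its center. Hence $\partial-\partial_0=[a,-]$ for some $a=\sum_{g\in R}a_gu_g$, with $a_g$ in the fraction field of $\widehat{\mathrm{Sym}}(E)$. This $a$ commutes with every $u_g$. In particular $a_1$ is central, and we may take $a_1=0$.

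We claim that $a\in C$. For every $f\in E$, the element $a_g(gf-f)$ is regular. If $g-1$ has rank at least two on $E$, this forces $a_g$ to be regular. Suppose it has rank one, with $gf=\zeta f$, $f\neq0$ and $\zeta\ne1$. Then $fa_g$ is regular. Since $a$ commutes with $u_g$, the element $a_g$ is $g$-invariant, so $g$ multiplies $fa_g$ by $\zeta$. But $g$ acts trivially modulo $f$. So $f$ divides $fa_g$, which proves the claim.

The image of $a$ in $C/\rad C=\C[R,\kappa]$ is central; say it acts on $\rho_y$ by $s_y$. Comparing $\partial$ and $\partial_0$ on $\rad C/\rad^2C$, we find that the two gradings on $\Ext^1_B(Fy,Fy')$ differ by the shift $s_{y'}-s_y$. For both gradings, the graded dimension of this group is symmetric in $y,y'$: for $\partial$ by the duality $\dagger$, and for $\partial_0$ because $E_d$ is real. So the shift is zero whenever the group is nonzero. Finally, by the Koszul resolution, the Ext algebra of $C/\rad C$ is the twisted crossed product of $\Lambda^*E^*$ with $R$. It is generated by $\Ext^0$ and $\Ext^1$, so the two gradings agree on all of it.
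\end{proof}

The polynomials $m_{x,\pi}$ are now defined. They form a unitriangular matrix by Proposition \ref{prop:langlands}, so the $q_{x,\pi}$ are polynomials too. Since $I_x$ is indecomposable, both involve only powers $v^j$ with $(-1)^j=\sgn(x)\sgn(\pi)$.

\begin{cor}\label{cor:euler}
For every cuspidal support and all $\pi,\pi'\in\Pi$,
$$
\EP_v(\pi,\pi')=\sum_{x,y}q_{x,\pi}(v)\,D_{x,y}(v)\,q_{y,\pi'}(v).
$$
\end{cor}

\begin{proof}
Applying $\dagger$ gives $[\pi']=\sum_yq_{y,\pi'}(v^{-1})[J_y]$. The pairing $\EP_v$ is linear in its first argument, and antilinear for $v\mapsto v^{-1}$ in its second.
\end{proof}

\begin{rem}
For $G$ split adjoint and $\sigma$ trivial, the construction in Proposition \ref{prop:positive} can be made over $\C$, and $V$ is the space of Langlands parameters. The $m_{x,\pi}$ are then the local intersection cohomology polynomials of \cite[\S8.6]{CG}. We do not use this.
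\end{rem}

\section{Proof of Theorem \ref{thm:discrete}}

\begin{proof}
Here $e=z$ by Proposition \ref{prop:e}. Suppose that $\Ext^i_\chi(\pi,\pi')_j\ne0$. By \eqref{eq:center}, both $\Ext^i(\pi,\pi')_j$ and $\Ext^{i+z}(\pi,\pi')_{j+2z}$ are nonzero. Proposition \ref{prop:bounds} gives $j\ge i$ from the first and $j\le i$ from the second. So $\Ext^i_\chi(\pi,\pi')$ is concentrated in degree $i$.

This says that the basic algebra $A_\chi$ of $K_\chi$ is Koszul. Its Ext algebra is then Koszul as well, and $A_\chi$ is generated in degrees $0$ and $1$ \cite[\S2]{BGS}. This proves (a). Part (b) is the parity condition of Proposition \ref{prop:bounds}.

As an $A_\chi$-module, $I_x$ is generated in degree $0$. Thus $\rad^jI_x$ is its part of degree at least $j$, which is the first assertion of (c). For the second, \eqref{eq:center} gives
$$
\EP_v(\pi,\pi')=(1-v^2)^z\sum_i\dim\Ext^i_\chi(\pi,\pi')(-v)^i.
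$$
Now put $v=-t$ in Corollary \ref{cor:euler}, noting that $D_{x,y}$ is even.
\end{proof}

\section{Proof of Theorem \ref{thm:tempered}}

\begin{proof}
Let $B$ be the quotient of $A$ by the idempotents of the $x\not\sim\tau$. Its finite-dimensional nilpotent modules form $\TT_\delta$. In this proof $\tau$ and $\tau'$ vary over the irreducibles of $\TT_\delta$. We have $I_\tau=J_\tau=\tau$, so $\Ext_B^*(\tau,\tau')=\Ext^*(\tau,\tau')$ is described by Proposition \ref{prop:standard}. Put $r=\dim E$. By Proposition \ref{prop:e}, the line $\Lambda^rE$ contributes in degree $r+e$. Therefore:
\begin{enumerate}[(i)]
\item $\Ext^a_B(\tau,\tau')_j=0$ unless $a\le r$ and $0\le j-a\le e$;
\item for each $\tau'$ there is a $\tau$ with $\Ext^r_B(\tau,\tau')_{r+e}\ne0$.
\end{enumerate}

Consider the complex of graded $B$-modules $N=\RHom_A(B,\pi)$. Its total cohomology is finite-dimensional, since $A$ is noetherian of finite graded global dimension. By adjunction $\RHom_A(\tau,\pi)=\RHom_B(\tau,N)$. So for each $j$ there is a spectral sequence
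$$
\Ext^a_B(\tau,H^bN)_j\Longrightarrow\Ext^{a+b}(\tau,\pi)_j.
$$
Call $j-a-b$ the \emph{excess} of a class. The differentials lower excess by one. By Proposition \ref{prop:bounds}, a surviving class has excess in $[0,e]$.

Say that a composition factor $\tau'\sh{-m}$ of $H^bN$ has excess $m-b$. By (i), it contributes only classes with excess in $[m-b,m-b+e]$. Suppose $N\ne0$, and let $s_-$ and $s_+$ be the least and greatest excess of a composition factor.

A factor $\tau'\sh{-m}$ of excess $s_-$ lies in the top degree of its $H^bN$, and so is a submodule. For $\tau=\tau'$ it gives a nonzero class with $a=0$ and excess $s_-$. No differential reaches this class, since $a=0$. All differentials vanish on it, since there are no classes of smaller excess. Hence $s_-\ge0$.

A factor of excess $s_+$ lies in the bottom degree of its $H^bN$, and so is a quotient. By (i), $\Ext^r_B(\tau,-)$ is right exact on finite-dimensional graded modules. So (ii) gives, for a suitable $\tau$, a nonzero class with $a=r$ and excess $s_++e$. All differentials vanish on this class, since $a=r$. None reaches it, since there are no classes of greater excess. Hence $s_++e\le e$.

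Thus every composition factor has excess zero. In other words, $H^bN$ is concentrated in degree $-b$, and $H^bN=\bigoplus_{\tau'}\tau'\sh{-b}^{\oplus n_b(\tau')}$ for some integers $n_b(\tau')\ge0$. The obstructions to splitting $N$ as the sum of its cohomology lie in sums of groups $\Ext_B^{d+1}(\tau,\tau')_d$, which vanish by (i). Therefore
\begin{equation}\label{eq:free}
\Ext^i(\tau,\pi)_j\cong\bigoplus_{\tau',b}\Ext^{i-b}(\tau,\tau')_{j-b}^{\oplus n_b(\tau')}.
\end{equation}
This also holds if $N=0$. Taking Euler characteristics and using Corollary \ref{cor:euler}, we get
$$
\sum_{\tau'}D_{\tau,\tau'}(v)\sum_bn_b(\tau')(-v)^b=\sum_{\tau'}D_{\tau,\tau'}(v)\,q_{\tau',\pi}(v).
$$
The matrix $D$ is the identity at $v=0$, so $q_{\tau',\pi}(-t)=\sum_bn_b(\tau')t^b$. This polynomial has nonnegative coefficients and is even or odd, so their sum is $|q_{\tau',\pi}(1)|$. The formula for $p_{\tau,\pi}$ is now \eqref{eq:free}, and $p_{\pi,\tau}=p_{\tau,\pi}$ by Proposition \ref{prop:dual}.
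\end{proof}

\section{Proof of Theorem \ref{thm:unitary}}

Give a polynomial ring the Hermitian product in which distinct monomials are orthogonal and $\prod X_a^{m_a}$ has squared norm $\prod m_a!$. This product is invariant under unitary changes of variables.

\begin{lemma}\label{lem:minors}
Let $f$ and $f'$ be products of principal minors of a generic $s\times s$ matrix. Suppose that each index $i$ is used the same number of times, say $m_i$, in $f$ as in $f'$. Then $(f,f')>0$.
\end{lemma}

\begin{proof}
Order the indices so that $m=(m_i)$ is a partition. Let $S_1,\dots,S_l$ be the index sets of the minors in $f$. Then $f(g)=(gw,w)$, where $w$ is the tensor product of the basis vectors indexed by $S_a$ in $\bigotimes_a\Lambda^{|S_a|}\C^s$. It has weight $m$. Decompose this space orthogonally into irreducible $\GL_s$-modules $V_\beta$. We obtain $f(g)=\sum_\beta\tr(gT_\beta\mid V_\beta)$, where $T_\beta$ is positive semidefinite and supported on the weight space $m$. Define $T'_\beta$ in the same way. By Schur's lemma for $U(s)\times U(s)$,
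$$
(f,f')=\sum_\beta C_\beta\tr(T_\beta T'_\beta),\qquad C_\beta>0.
$$
Every term is nonnegative. For $\beta=m$ the weight space is a line, so it is enough to show that $T_m\ne0$; the same argument applies to $T'_m$.

View $w$ in $\Lambda^*(\C^s\otimes\C^l)$. The $\GL_s$-weight space of weight $m$ is $\bigotimes_i\Lambda^{m_i}\C^l$, and $w$ is a pure tensor in it. By skew Howe duality \cite{Ho}, the $V_m$-isotypic part of this weight space is its Cartan component for $\GL_l$. Projection to the Cartan component is multiplication in the domain $\C[\GL_l/U]$, with $U$ maximal unipotent. It does not kill a pure tensor, so $T_m\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Let $\pi,\pi'\in\Pi$ be unitary. By \cite{Ze}, the Grothendieck ring of the general linear groups is the polynomial ring on the essentially square-integrable representations. These are indexed by segments $\Delta$, and the monomials are the standard representations. All $R$-groups are trivial, so $D$ is diagonal. If $x$ contains $\Delta$ with multiplicity $m_\Delta$, then
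$$
D_{x,x}(v)=\prod_\Delta\prod_{d=1}^{m_\Delta}(1-v^{2d}).
$$

Assume first that $\pi$ and $\pi'$ are of Arthur type, that is, products of unitary Speh representations $u(\omega,a,b)$ with $\omega$ unitary supercuspidal. Tadi\'c's formula \cite{Ta2} reads $u(\omega,a,b)=\pm\det(X_{ij})$, where $i,j$ run from $(a-b)/2$ to $(a+b)/2-1$. Here $X_{ij}$ is the variable of the segment $[\omega|\cdot|^{-i},\omega|\cdot|^j]$ if $i+j\ge0$, is $1$ if $i+j=-1$, and is $0$ otherwise. The part of lowest degree of this determinant is, up to sign, the principal minor with indices from $|a-b|/2$ to $(a+b)/2-1$.

So the lowest parts of $[\pi]$ and $[\pi']$ are $\pm f$ and $\pm f'$, where $f,f'$ are products of principal minors of a generic matrix indexed by pairs $(\omega,i)$ with $i\ge0$. The diagonal term of $f$ writes $\theta$ as a union of, say, $r$ segments centered at $0$. There is only one way to do this, so Lemma \ref{lem:minors} applies to $f,f'$. Moreover, $\theta$ has exactly $r$ points with exponent $0$ or $1/2$, and no segment contains two of them. Hence every $x\in\Pi$ has at least $r$ segments. Corollary \ref{cor:euler} now gives
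$$
\lim_{v\to1}\frac{\EP_v(\pi,\pi')}{(1-v^2)^r}
=\sum_{x\text{ with $r$ segments}}q_{x,\pi}(1)\,q_{x,\pi'}(1)\prod_\Delta m_\Delta!
=\pm(f,f')\ne0.
$$
Thus some $\Ext^i(\pi,\pi')$ is nonzero.

In general, by \cite{Ta1}, $\pi$ is a product of representations $\pi_\alpha|\det|^\alpha$, with distinct $\alpha\in(-\frac12,\frac12)$ and each $\pi_\alpha$ of Arthur type. The same holds for $\pi'$. The support of $\pi_\alpha|\det|^\alpha$ is a union of segments centered at $\alpha$. Segments whose centers differ by less than $1$ are not linked, and $\theta$ has only one decomposition into pairwise unlinked segments \cite{Ze}. So $\pi_\alpha$ and $\pi'_\alpha$ have the same cuspidal support for each $\alpha$.

Replace the exponents $\alpha$ by complex variables $s_\alpha$, obtaining families $\pi_s$ and $\pi'_s$. For very general $s$, different factors lie on different cuspidal lines. Then Frobenius reciprocity, the geometric lemma and the K\"unneth formula give
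$$
\Ext^*(\pi_s,\pi'_s)=\bigotimes_\alpha\Ext^*(\pi_\alpha,\pi'_\alpha)\ne0.
$$
It remains to note that $\dim\Ext^i(\pi_s,\pi'_s)$ is upper semicontinuous. Indeed, let $\mathcal O$ be the coordinate ring of the torus of twists, and let $\mathcal H$ be the Hecke algebra of a small congruence subgroup. The two families give modules over the noetherian algebra $\mathcal H\otimes\mathcal O$ that are finite and free over $\mathcal O$. Resolve the first by finitely generated free modules, and take Hom into the second. The result is a complex of finite free $\mathcal O$-modules whose fiber at $s$ computes $\Ext^*(\pi_s,\pi'_s)$.
\end{proof}

\section{A question of Koszulity}\label{sec:question}

If $e>z$, then \eqref{eq:serre} shows that $A_\chi$ is not Koszul for our grading. One might hope to repair this with another grading, as one can for the tempered categories of Proposition \ref{prop:OS}. The following example rules that out.

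\begin{prop}
Let $G=\GL_4(k)$, and let $\theta$ be the cuspidal support of $\pi=\St_2\times\mathbf 1_2$. Then $p_{\pi,\pi}(t)=(1+t)^2(1+t^2)$, and $\Ext^2(\pi,\pi)$ is not spanned by products of first extensions between irreducible representations.
\end{prop}

\begin{proof}
The set $\Pi$ consists of $\tau=\St_2\times\St_2$, $\tau^\sharp=\mathbf 1_2\times\mathbf 1_2$ and $\pi=\pi^\sharp$. We have $n=e=4$ and $z=1$. The representation $I_\pi$ is a nonsplit extension of $\pi$ by $\tau$. So $q_{\tau,\pi}=-v^a$ for some $a\geq1$, and \eqref{eq:free} shows that $a=1$ and that $\Ext^1(\tau,\pi)$ has degree $1$. By Proposition \ref{prop:dual} and \eqref{eq:serre}, every first extension between $\pi$ and either $\tau$ or $\tau^\sharp$ has degree $1$.

Corollary \ref{cor:euler} gives
$$
\EP_v(\pi,\pi)=(1-v^2)^3+v^2(1-v^2)(1-v^4)=(1-v^2)(1-v^2+v^4-v^6).
$$
Put $Y^i=\Ext^i_\chi(\pi,\pi)$. By \eqref{eq:center} and \eqref{eq:serre}, $\dim Y^i_j=\dim Y^{3-i}_{6-j}$. Since $\Hom(\tau,\pi)=\Hom(I_\pi,\tau)=0$, the group $\Ext^1(\pi,\pi)$ embeds in $\Ext^1(I_\pi,J_\pi)$, which has degree $2$. Hence $Y^i$ has degree $2i$ for $0\le i\le3$, and the Euler characteristic shows that it is a line. This gives $p_{\pi,\pi}$, and shows that $\Ext^2(\pi,\pi)$ is a plane of degree $4$.

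Products of first extensions passing through $\tau$ or $\tau^\sharp$ have degree $2$, so they vanish. The two unramified twists of $\St_2\boxtimes\mathbf 1_2$ generate an exterior algebra of self-extensions on $\GL_2(k)\times\GL_2(k)$. The classes they induce in $\Ext^1(\pi,\pi)$ are independent, since the functor $F$ of Proposition \ref{prop:standard} takes them to independent unramified twists of $F(\pi)$. They therefore span $\Ext^1(\pi,\pi)$. So the products of self-extensions of $\pi$ span at most a line in $\Ext^2(\pi,\pi)$.
\end{proof}

By \eqref{eq:center}, the algebra $\bigoplus\Ext^*_\chi(\pi,\pi')$ for this cuspidal support is not generated in degrees $0$ and $1$ either.

\begin{thebibliography}{BBD}

\bibitem[AP]{AP} J.~D. Adler and D. Prasad, \emph{Extensions of representations of $p$-adic groups}, arXiv:1108.3668.

\bibitem[An]{An} J. Antor, \emph{Geometric realizations of affine Hecke algebras with unequal parameters}, arXiv:2505.02942.

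\bibitem[BC]{BC} D. Barbasch and D. Ciubotaru, \emph{Hermitian forms for affine Hecke algebras}, preprint, 2013.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BK]{BK} J. Brundan and A. Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. 178 (2009).

\bibitem[Ch1]{Ch1} K.~Y. Chan, \emph{Duality for Ext-groups and extensions of discrete series for graded Hecke algebras}, Adv. Math. 294 (2016).

\bibitem[Ch2]{Ch2} K.~Y. Chan, \emph{Some methods of computing first extensions between modules of graded Hecke algebras}, arXiv:1510.05410.

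\bibitem[CZ]{CZ} K.~Y. Chan and P. Zhou, \emph{On Ext-groups between Arthur-type modules of the graded Hecke algebras of type A}, arXiv:2611.22961.

\bibitem[Che]{Che} Q. Chen, \emph{The extension groups of one K-type representations of graded Hecke algebra}, arXiv:2611.04535.

\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[CH]{CH} D. Ciubotaru and X. He, \emph{The cocenter of the graded affine Hecke algebra and the density theorem}, J. Pure Appl. Algebra 220 (2016).

\bibitem[CS]{CS} C. Cunningham and J. Steele, \emph{Koszul duality for generalised Steinberg representations of $p$-adic groups}, arXiv:2408.05103.

\bibitem[Da]{Da} J.-F. Dat, \emph{Espaces sym\'etriques de Drinfeld et correspondance de Langlands locale}, Ann. Sci. \'Ec. Norm. Sup. 39 (2006).

\bibitem[De]{De} R. Denomme, \emph{Affine Hecke algebras and quiver Hecke algebras}, arXiv:1311.3745.

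\bibitem[He]{He} V. Heiermann, \emph{D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[Ho]{Ho} R. Howe, \emph{Perspectives on invariant theory}, The Schur lectures (1992), Israel Math. Conf. Proc. 8, 1995.

\bibitem[Ka1]{Ka1} S. Kato, \emph{An exotic Deligne--Langlands correspondence for symplectic groups}, Duke Math. J. 148 (2009).

\bibitem[Ka2]{Ka2} S. Kato, \emph{An algebraic study of extension algebras}, arXiv:1207.4640.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem[NP]{NP} M. Nori and D. Prasad, \emph{On a duality theorem of Schneider--Stuhler}, J. Reine Angew. Math. 762 (2020).

\bibitem[OS]{OS} E. Opdam and M. Solleveld, \emph{Extensions of tempered representations}, Geom. Funct. Anal. 23 (2013); arXiv:1105.3802.

\bibitem[Or]{Or} S. Orlik, \emph{On extensions of generalized Steinberg representations}, J. Algebra 293 (2005).

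\bibitem[Re]{Re} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Soc. Math. France, 2010.

\bibitem[Sa]{Sa} J. Sauter, \emph{Generalized quiver Hecke algebras}, preprint, 2013.

\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[So]{So} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022); arXiv:2005.07899.

\bibitem[Ta1]{Ta1} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).

\bibitem[Ta2]{Ta2} M. Tadi\'c, \emph{On characters of irreducible unitary representations of general linear groups}, Abh. Math. Sem. Univ. Hamburg 65 (1995).

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011).

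\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup. 13 (1980).

\end{thebibliography}

\end{document}
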